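\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{pro}{Proposition}
\newtheorem{defi}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\En}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\n}{\mathbf n}
\newcommand{\e}{\varepsilon}

\title{Infinite bubble towers for supercritical elliptic equations in arbitrary domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract :} We study the positive solutions of $\Delta u+\lambda u+u^p=0$ with Dirichlet boundary condition in a bounded domain of $\R^N$, $N\ge3$, for any fixed exponent $\frac{N+2}{N-2}<p<\frac{N+1}{N-3}$. Nothing is assumed on the geometry or the topology of the domain. We prove that blow up with bounded energy always consists of finitely many interior towers, whose limit is a singular solution. In a generic domain, we prove that either the problem is solvable for every $\lambda$ below the first eigenvalue, or its number of solutions is unbounded. In a generic star-shaped domain we determine all large solutions, and there are infinitely many for some value of $\lambda$.

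\section{Introduction}

This paper is about the problem
\begin{equation}\label{P}
\left\{\begin{array}{rcll}
\Delta u+\lambda u+u^p&=&0&\mbox{in }\Omega,\\
u&>&0&\mbox{in }\Omega,\\
u&=&0&\mbox{on }\partial\Omega,
\end{array}\right.
\end{equation}
where $\Omega\subset\R^N$, $N\ge3$, is a bounded connected open set of class $C^3$, $\lambda\in\R$ and $p>p_N:=\frac{N+2}{N-2}$. Solutions exist only for $\lambda<\lambda_1$, the first Dirichlet eigenvalue. An unbounded connected set of solutions bifurcates from $(\lambda_1,0)$ \cite{CR,R}. One would like to know where it goes.

In a ball the answer is classical \cite{BuN,MP,DF,GW}. The solutions form a curve which converges to a solution $(\lambda_*,u_*)$ that is singular at the center. Below the exponent of Joseph and Lundgren \cite{JL}, the curve crosses $\lambda=\lambda_*$ infinitely many times. The proofs use ordinary differential equations.

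Del Pino, Dolbeault and Musso \cite{DDM} showed that, as $p\to p_N$, the successive turns of this curve are towers of bubbles. Ge, Jing and Pacard \cite{GJP} constructed such towers in general domains. In their theorem the number of bubbles is chosen first, $p$ is then taken close to $p_N$, and a function built from Green's function must have a nondegenerate critical point.

Less is known for a fixed exponent without radial symmetry. For problems of this type, Dancer \cite{D1,D2} obtained infinitely many turning or bifurcation points (see also \cite{F}), and Wang and Wei \cite{WW} obtained singular weak solutions in convex domains. Singular solutions of the Gelfand problem in perturbed balls were built in \cite{DD}. These results do not give arbitrarily many solutions for one value of $\lambda$, since successive folds of a curve need not overlap.

Here we keep $p$ fixed, we allow any domain, and we let the number of bubbles tend to infinity.

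\section{Statement of the results}

We assume throughout that
\begin{equation}\label{range}
p_N<p<p_{N-1}:=\frac{N+1}{N-3},
\end{equation}
which means $p>5$ when $N=3$. We set
\[
m:=\frac2{p-1},\qquad a:=N-2-2m,\qquad b:=m(N-2-m),\qquad c_p:=b^{\frac1{p-1}},
\]
\[
\omega:=\sqrt{N-2+a-a^2/4},\qquad \zeta:=-\frac a2+i\omega .
\]
Condition (\ref{range}) says that $0<a<1$. A {\it solution} is a pair $(\lambda,u)$ which satisfies (\ref{P}) classically. Its {\it energy} is $\En(u):=\int_\Omega u^{p+1}$.

Fix any smooth bounded domain $\Omega_0$ and any integer $l\ge3$. The $C^l$ embeddings $h:\overline\Omega_0\to\R^N$ form an open subset of a separable Banach space. A property holds in a {\it generic domain} if it holds in $h(\Omega_0)$ for all $h$ in a countable intersection of dense open sets. We call $\Omega$ strictly star-shaped if $x\cdot\n>0$ on $\partial\Omega$, where $\n$ is the outer normal. This is an open condition.

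\begin{theorem}\label{main}
In a generic domain, at least one of the following holds.
\begin{itemize}
\item[(a)] Problem (\ref{P}) has a solution for every $\lambda\in(-\infty,\lambda_1)$.
\item[(b)] There is $\lambda_*$ such that the number of solutions of (\ref{P}), as a function of $\lambda$, is unbounded in every neighborhood of $\lambda_*$.
\end{itemize}
In a generic strictly star-shaped domain, (\ref{P}) has infinitely many solutions for some $\lambda_*\in(0,\lambda_1)$.
\end{theorem}

This follows from three more precise results. Let $w$ be the radial solution of $\Delta w+w^p=0$ in $\R^N$ with $w(0)=1$, and set
\[
w_\delta(y):=\delta^{-m}w(y/\delta)\quad(\delta>0),\qquad w_0(y):=c_p|y|^{-m}.
\]

\begin{defi}
A pair $(\lambda,u)$ is a singular solution if there is a finite nonempty set $S\subset\Omega$ such that $u\in C^2(\overline\Omega\setminus S)$ satisfies (\ref{P}) away from $S$, and
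$u(x+y)=w_0(y)(1+O(|y|^{3/2}))$ as $y\to0$, for each $x\in S$.
\end{defi}

The first two results hold in every domain.

\begin{theorem}\label{blow}
Let $(\lambda_n,u_n)$ be solutions with $|\lambda_n|+\En(u_n)$ bounded and $\max u_n\to\infty$. A subsequence converges in $\R\times L^{p+1}(\Omega)$ to a singular solution, with singular points $x_1,\dots,x_k$. There are $\xi_{i,n}\to x_i$, $\delta_{i,n}\to0$ and $C,r_0>0$ such that
\begin{equation}\label{tower}
\left|\frac{u_n(\xi_{i,n}+y)}{w_{\delta_{i,n}}(y)}-1\right|\le C|y|^{3/2}\ \mbox{ for }|y|\le r_0,
\qquad u_n\le C\ \mbox{ outside }\bigcup_iB(\xi_{i,n},r_0).
\end{equation}
The Morse index of $u_n$ is $\frac\omega\pi\sum_i\log(1/\delta_{i,n})+O(1)$.
\end{theorem}

\begin{theorem}\label{var}
Let $I$ be a bounded open interval. Assume that the energy is unbounded on a connected set of solutions contained in $I\times C(\overline\Omega)$. Let $\#(\lambda,K)$ be the number of solutions with parameter $\lambda$ and energy at most $K$. Then, for some $c>0$ and all large $K$,
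\[
\int_I\#(\lambda,K)\,d\lambda\ \ge\ c\,K^{\frac{p-1}{p+1}}.
\]
\end{theorem}

\begin{theorem}\label{gen}
The following holds in a generic domain.
\begin{itemize}
\item[(i)] Every singular solution has exactly one singular point. For each $K$, only finitely many satisfy $|\lambda|+\En(u)\le K$.
\item[(ii)] Every singular solution $(\lambda_*,u_*)$ is the limit in $\R\times L^{p+1}(\Omega)$, as $\delta\to0$, of a $C^1$ curve of solutions $(\lambda(\delta),u_\delta)$ with $\max u_\delta=\delta^{-m}$. There is $\Lambda\in\C\setminus\{0\}$ such that
\begin{equation}\label{osc}
\lambda(\delta)=\lambda_*+\Re(\Lambda\delta^{-\zeta})+o(\delta^{a/2}),\qquad
\delta\lambda'(\delta)=-\Re(\zeta\Lambda\delta^{-\zeta})+o(\delta^{a/2}).
\end{equation}
\item[(iii)] For each $K$, all solutions with $|\lambda|+\En(u)\le K$ and $\max u$ large enough lie on these curves.
\end{itemize}
\end{theorem}

Section 3 contains applications. Section 4 collects known facts on entire solutions. In sections 5 and 6 we find all solutions in a ball which are close to $w_\delta$, uniformly down to $\delta=0$. Theorem \ref{blow} is proved in section 7, and the other theorems in section 8.

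\section{Applications and comments}

\noindent{\bf Application 1} Let $\Omega$ be strictly star-shaped and set $\kappa:=\frac12-\frac1{p+1}$. Pohozaev's identity \cite{Po} is
\begin{equation}\label{poho}
\frac12\int_{\partial\Omega}|\nabla u|^2\,x\cdot\n+a\kappa\int_\Omega u^{p+1}=\lambda\int_\Omega u^2 .
\end{equation}
Hence $0<\lambda<\lambda_1$ and, by H\"older's inequality, the energy of all solutions is bounded. So Theorem \ref{blow} describes every unbounded sequence of solutions, and every such domain has a singular solution.

If $\Omega$ is also generic, the large solutions form finitely many curves satisfying (\ref{osc}). Each curve contains a sequence of solutions $u_\ell$ with $\lambda=\lambda_*$ and
\[
\max u_{\ell+1}/\max u_\ell\longrightarrow e^{\pi m/\omega}.
\]
For $\lambda$ near $\lambda_*$ it contains at least $\frac{2\omega}{\pi a}\log\frac1{|\lambda-\lambda_*|}-C$ solutions. These two rates do not depend on the domain.

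\medskip
\noindent{\bf Application 2} In a generic domain where the problem with $\lambda=0$ has no solution, alternative (b) of Theorem \ref{main} holds. Also, for a prescribed $\lambda$, a generic domain has no singular solution with this parameter (see section 8.2). In such a domain, an energy bound implies an $L^\infty$ bound for the solutions with this parameter.

\medskip
\noindent{\bf Comments} In \cite{DDM,GJP} the bubbles of a tower are the humps of $r\mapsto r^mu$. By (\ref{V}) below, $r^mw_\delta$ has $\frac\omega{2\pi}\log\frac1\delta+O(1)$ humps in the unit ball. Thus the Morse index in Theorem \ref{blow} is twice the number of bubbles, up to a bounded error, and a singular point is an infinite tower.

Theorem \ref{blow} fails for every $p>p_{N-1}$. Write $x=(\varrho e^{i\vartheta},x')$ and take the solid torus $(\varrho-1)^2+|x'|^2<\tau^2$, as in \cite{Pas}. For solutions independent of $\vartheta$, the multiplier $(\varrho-1)\partial_\varrho u+x'\cdot\nabla_{x'}u$ gives
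\[
\left(\frac{N-3}2-\frac{N-1}{p+1}-C\tau\right)\int u^{p+1}\le(\lambda+C\tau|\lambda|)\int u^2 .
\]
For small $\tau$, the branch of such solutions has $\lambda>0$ and bounded energy. It therefore blows up, and it does so along a circle.

We do not know whether Theorem \ref{main} holds without genericity, or for $p\ge p_{N-1}$. Alternative (a) holds in an annulus, and we make no claim on multiplicity when it holds.

Several tools are borrowed. The monotonicity formula is Pacard's \cite{Pa1,Pa2}. The separate treatment of low modes and the matching of Cauchy data follow \cite{MaP,GJP}. Transversality with respect to the domain is in the manner of Saut and Temam \cite{ST}, and the use of analyticity on branches is due to Dancer \cite{D0}. The idea that an unstable cone has positive codimension has a counterpart for minimal hypersurfaces \cite{LW}.

\section{Positive solutions of $\Delta u+u^p=0$ in $\R^N$}

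The function $w$ is positive and $w'(r)<0$ for $r>0$. The function $V(t):=e^{mt}w(e^t)$ solves
\[
V''+aV'-bV+V^p=0
\]
and tends to $c_p$ as $t\to+\infty$ \cite{JL}, \cite[section 4]{GJP}. Since $(p-1)b=N-2+a$, this equilibrium is a focus with eigenvalues $\zeta,\bar\zeta$. Hence there is $\alpha\in\C\setminus\{0\}$ such that
\begin{equation}\label{V}
V(t)=c_p\left(1+\Re(\alpha e^{\zeta t})+O(e^{-at})\right)\qquad\mbox{as }t\to+\infty,
\end{equation}
and the expansion can be differentiated. We set
\[
A:=a+2V'/V,\qquad H:=(p-1)V^{p-1},\qquad H_\infty:=N-2+a .
\]
The functions $A$ and $H$ are bounded, with all their derivatives, and $(A,H)=(N-2,0)+O(e^{2t})$ at $-\infty$.

We fix $\sigma$ with $a/2<\sigma<\min(a,1/2)$. There are $A_1,H_1\in\C$ such that, for all $t\in\R$ and $0\le\gamma\le a/2$,
\begin{equation}\label{AH}
\begin{array}{l}
(A,H)(t)=(a,H_\infty)+O(e^{-\gamma t}),\\[1mm]
(A,H)(t)=(a,H_\infty)+\Re\left(e^{\zeta t}(A_1,H_1)\right)+O(e^{-\sigma t}).
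\end{array}
\end{equation}

We need two rigidity theorems. The first is due to Gidas and Spruck \cite{GS} and to Bidaut-V\'eron and V\'eron \cite{BV}. It applies because $p<p_{N-1}$ and $(p-1)b<N-1$. The second is due to Zou \cite{Z}.

\begin{pro}\label{rigid}
Assume (\ref{range}).
\begin{itemize}
\item[(i)] The only nonnegative $C^2$ solutions of $\Delta_{S^{N-1}}\phi-b\phi+\phi^p=0$ on $S^{N-1}$ are $0$ and $c_p$.
\item[(ii)] A positive solution of $\Delta U+U^p=0$ in $\R^N$ with $U=O(|y|^{-m})$ at infinity is radial about some point.
\end{itemize}
\end{pro}

\section{Linear results}

Fix $q>N$. Let $X_\nu$ be the space of functions on $(-\infty,0)\times S^{N-1}$ with finite norm
\[
\|\psi\|_{X_\nu}:=\sup_{\tau\le0}e^{-\nu\tau}\|\psi\|_{W^{2,q}((\tau-1,\tau)\times S^{N-1})},
\]
and define $Y_\nu$ in the same way with $L^q$. Let $\Pi$ be the projection which removes the spherical harmonics of degree $0$ and $1$, and let $Z:=\Pi\,W^{2-1/q,q}(S^{N-1})$.

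For $s\in[-\infty,0]$ we put $A_s:=A(\cdot-s)$ and $H_s:=H(\cdot-s)$. These are the constants $a$ and $H_\infty$ when $s=-\infty$. We consider
\[
L_s:=\partial_t^2+A_s\partial_t+\Delta_{S^{N-1}}+H_s .
\]
With $y=e^t\theta$, the equation $L_s\psi=0$ says that $w_{e^s}\psi$ solves the linearization of $\Delta u+u^p=0$ at $w_{e^s}$.

\begin{pro}\label{lin}
Let $1<\nu\le3/2$. The map $\psi\mapsto(L_s\psi,\Pi\psi(0,\cdot))$ is an isomorphism from $X_\nu$ onto $Y_\nu\times Z$. Its inverse is bounded independently of $s\in[-\infty,0]$.
\end{pro}

\begin{proof}
Let $(f,\varphi)$ be the data. The operator $L_s$ preserves the degree of spherical harmonics.

{\bf Step 1.} In degrees $0$ and $1$ we have ordinary differential equations whose coefficients converge exponentially as $t-s\to\pm\infty$. The limiting characteristic roots are $\{0,2-N\}$ and $\{1,1-N\}$ at $-\infty$, and $\{\zeta,\bar\zeta\}$ and $\{-1,1-a\}$ at $+\infty$. They are simple and have real part at most $1$.

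By Gronwall's lemma, the fundamental matrix from time $\tau$ to time $t\ge\tau$ is bounded by $Ce^{t-\tau}$, uniformly in $s$. Since $\nu>1$, variation of constants starting from $-\infty$ gives the only solution in $X_\nu$, with a uniform bound.

{\bf Step 2.} For the higher degrees we build a barrier for $M_s:=\partial_t^2+A_s\partial_t+H_s-2N$. The function $e^{-\nu t}M_0e^{\nu t}$ tends to $(\nu-2)(\nu+N)<0$ at $-\infty$, and to $\nu^2+a\nu+a-N-2<0$ at $+\infty$. So $M_0e^{\nu t}\le-ce^{\nu t}$ for $|t|\ge t_0$, for some $t_0$.

Let $z(t):=-w'(e^t)/w(e^t)$, which is positive and bounded. Translation invariance gives $L_0(z\theta_1)=0$, that is, $M_0z=-(N+1)z$. Choose $C_1$ with $C_1e^{\nu t}>z$ on $[-t_0,\infty)$. Then $\min(z,C_1e^{\nu t})$ is a weak supersolution on $\R$, equal to $z$ on $[-t_0,\infty)$. For large $C_2$,
\[
\beta:=e^{\nu t}+C_2\min(z,C_1e^{\nu t})\quad\mbox{satisfies}\quad e^{\nu t}\le\beta\le Ce^{\nu t},\quad M_0\beta\le-ce^{\nu t}.
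\]
The function $\beta_s:=e^{\nu s}\beta(\cdot-s)$ has the same properties for $M_s$. We take $\beta_{-\infty}:=e^{\nu t}$. In particular, $M_s$ satisfies the maximum principle on bounded intervals.

{\bf Step 3.} Let $\psi=\Pi\psi$ solve $L_s\psi=\Pi f$ on $(-T,0)\times S^{N-1}$, with boundary values $0$ at $t=-T$ and $\varphi$ at $t=0$. Set $\eta(t):=\|\psi(t,\cdot)\|_{L^2}$ and $\bar f(t):=\|f(t,\cdot)\|_{L^2}$, with $\bar f=0$ for $t>0$. Since $-\Delta_{S^{N-1}}\ge2N$ on the range of $\Pi$, we have $M_s\eta\ge-\bar f$ where $\eta>0$.

The function $\eta_1:=\frac14e^{-2|\cdot|}*\bar f\ge0$ satisfies $-\eta_1''+4\eta_1=\bar f$ and $\eta_1+|\eta_1'|\le C\|f\|_{Y_\nu}e^{\nu t}$. Hence $M_s(\eta-\eta_1)\ge-C\|f\|_{Y_\nu}e^{\nu t}$ where $\eta>0$, and
\[
\eta\le\eta_1+C(\|f\|_{Y_\nu}+\|\varphi\|_Z)\,\beta_s .
\]
This gives uniqueness, hence existence, on the finite cylinder. Local elliptic estimates give the weighted $W^{2,q}$ bound, and we let $T\to\infty$. For uniqueness in $X_\nu$, compare $\eta$ with arbitrarily small multiples of the barrier of a weight $\nu'\in(1,\nu)$.
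\end{proof}

\section{Solutions of $\Delta u+\mu u+u^p=0$ in the unit ball}

A function $U=w_{e^s}(1+\psi)$ solves $\Delta U+\mu U+U^p=0$ in the punctured unit ball if and only if
\[
\mathcal N_s(\psi):=\partial_t^2\psi+A_s\partial_t\psi+\Delta_{S^{N-1}}\psi+H_s\,g(\psi)+\mu e^{2t}(1+\psi)=0,
\]
where $g(\psi):=\frac{(1+\psi)^p-1-\psi}{p-1}=\psi+O(\psi^2)$.

\begin{pro}\label{inner}
There are $\e_0,\e_1\in(0,\frac12)$ with the following properties.
\begin{itemize}
\item[(i)] For $s\in[-\infty,0]$ and $|\mu|+\|\varphi\|_Z<\e_1$, there is exactly one $\psi\in X_{3/2}$ with $\mathcal N_s(\psi)=0$, $\Pi\psi(0,\cdot)=\varphi$ and $\sup|\psi|<\e_0$. It satisfies $\|\psi\|_{X_{3/2}}\le C(|\mu|+\|\varphi\|_Z)$.
\end{itemize}
Let $U(s,\mu,\varphi):=w_{e^s}(1+\psi)$, and let $\K(s,\mu,\varphi)$ be its Cauchy data $(U,\partial_rU)$ on $S^{N-1}$. They belong to $\mathcal T:=W^{2-1/q,q}\times W^{1-1/q,q}$.
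\begin{itemize}
\item[(ii)] The map $\K$ is smooth for finite $s$, and $\K(-\infty,\cdot)$ is smooth. As $s\to-\infty$, locally uniformly in $(\mu,\varphi)$, we have $\K(s,\cdot)\to\K(-\infty,\cdot)$ in $C^1$ and
\[
\partial_s\K=-\Re(\zeta e^{-\zeta s}\K_1)+o(e^{as/2}).
\]
Here $\K_1$ is continuous in $(\mu,\varphi)$. It is the Cauchy data of a complex solution $U_1$ of the linearized equation at $U(-\infty,\mu,\varphi)$, and
\[
U_1/w_0-\alpha e^{\zeta t}\in X_{(3-a)/2}.
\]
\end{itemize}
\end{pro}

For finite $s$ the function $U$ is bounded, hence smooth at the origin, with $U(0)=e^{-ms}$ and $\nabla U(0)=0$.

\begin{proof}
{\bf Step 1.} If $|\psi|,|\tilde\psi|<\e_0$, then $\mathcal N_s(\psi)-\mathcal N_s(\tilde\psi)=\tilde L(\psi-\tilde\psi)$, where $\tilde L-L_s$ is multiplication by a function of size $O(\e_0+|\mu|)$. Take $\e_0,\e_1$ so small that Proposition \ref{lin} holds for all such $\tilde L$, with the weights $\frac32$, $\frac{3-a}2$ and $\frac32-\sigma$. This gives uniqueness.

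Existence and the estimate follow from the contraction principle, after decreasing $\e_1$. The derivatives of $\mathcal N_s$ with respect to $(s,\mu,\psi)$ are bounded uniformly in $s$. By the implicit function theorem, so are the derivatives of every order of $\psi$ with respect to $(s,\mu,\varphi)$.

{\bf Step 2.} Fix $(\mu,\varphi)$. Let $\psi_s$ be the solution for finite $s$, and $\psi_*$ the solution for $s=-\infty$. The difference $d:=\psi_s-\psi_*$ satisfies $\Pi d(0,\cdot)=0$ and
\[
\tilde L_sd=-(A_s-a)\partial_t\psi_*-(H_s-H_\infty)g(\psi_*),
\]
with $\tilde L_s$ as in Step 1. By (\ref{AH}), $\|d\|_{X_{(3-a)/2}}\le Ce^{as/2}$.

Let $\tilde L_*$ be the linearization of $\mathcal N_{-\infty}$ at $\psi_*$. Define the complex function $d_1\in X_{(3-a)/2}$ by
\[
\tilde L_*d_1=-e^{\zeta t}\left(A_1\partial_t\psi_*+H_1g(\psi_*)\right),\qquad\Pi d_1(0,\cdot)=0 .
\]
By (\ref{AH}) and the bound on $d$, the coefficients of $\tilde L_s-\tilde L_*$ are $O(e^{-(\sigma-a/2)(t-s)})$. Using (\ref{AH}) again, $\tilde L_s(d-\Re(e^{-\zeta s}d_1))=O(e^{\sigma s})$ in $Y_{3/2-\sigma}$. Therefore
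\[
\psi_s=\psi_*+\Re(e^{-\zeta s}d_1)+O(e^{\sigma s})\qquad\mbox{in }X_{3/2-\sigma}.
\]
Together with (\ref{V}), this gives, in $W^{2,q}$ of every annulus $r<|y|<1$,
\begin{equation}\label{expU}
U(s,\mu,\varphi)=U(-\infty,\mu,\varphi)+\Re(e^{-\zeta s}U_1)+O(e^{\sigma s}),
\end{equation}
where $U_1:=w_0(\alpha e^{\zeta t}(1+\psi_*)+d_1)$. Subtract the equations for $U(s)$ and $U(-\infty)$, divide by $e^{as/2}$, and let $s\to-\infty$ with $\omega s$ fixed modulo $2\pi$. This shows that $U_1$ solves the linearized equation.

{\bf Step 3.} The Cauchy data $R$ of the remainder in (\ref{expU}) are $O(e^{\sigma s})$ and have bounded derivatives of every order. On unit intervals in $s$ we use the inequality $\|R'\|\le C(\|R\|+\|R\|^{1-1/j}\|R^{(j)}\|^{1/j})$. For large $j$ it gives $\partial_sR=o(e^{as/2})$. The same inequality along segments in $(\mu,\varphi)$ gives the $C^1$ convergence.
\end{proof}

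\section{The blow up analysis}

\subsection{The monotonicity formula}

Extend a solution $u$ by $0$ outside $\Omega$, and let $e(u):=\frac12|\nabla u|^2-\frac\lambda2u^2-\frac1{p+1}u^{p+1}$. For $B=B(x,r)$ we define
\[
P(u;x,r):=r^{-a}\int_Bu^{p+1},\qquad Q(u;x,r):=r^{-a-1}\int_{\partial B}u^2,
\]
\[
E(u;x,r):=r^{-a}\int_Be(u)+\frac m2\,Q(u;x,r).
\]
These quantities are invariant under the scaling $u\mapsto\rho^mu(\rho\,\cdot)$, $\lambda\mapsto\rho^2\lambda$. Multiply the equation by $u$ and by $(y-x)\cdot\nabla u$, and integrate over $B\cap\Omega$. For almost every $r$ we get
\begin{equation}\label{EP}
E=\kappa P+\frac r4\,\partial_rQ,
\end{equation}
\begin{equation}\label{mono}
r^{a+1}\partial_rE=r\int_{\partial B}\left(\partial_ru+\frac mru\right)^2-\lambda\int_Bu^2+\frac12\int_{B\cap\partial\Omega}|\nabla u|^2\,(y-x)\cdot\n .
\end{equation}
H\"older's inequality gives
\begin{equation}\label{hold}
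r^{-a-2}\int_Bu^2\le CP^{\frac2{p+1}}.
\end{equation}

\begin{lem}\label{morrey}
If a solution satisfies $|\lambda|+\En(u)\le K$, then $\int_{\partial\Omega}|\nabla u|^2\le C$ and $P(u;x,r)\le C$ for all $x\in\overline\Omega$ and $r>0$, where $C$ depends only on $K$, $p$ and $\Omega$.
\end{lem}

\begin{proof}
The equation bounds $\int|\nabla u|^2$. The first estimate follows by multiplying the equation by $X\cdot\nabla u$, where $X$ is a smooth vector field with $X\cdot\n>0$ on $\partial\Omega$.

Fix $x\in\overline\Omega$ and $R>\mathrm{diam}\,\Omega$, and let $P^*:=\sup_rP(r)$, which is finite. For $y\in\partial\Omega$ we have $(y-x)\cdot\n(y)\ge-C|y-x|^2$. Thus (\ref{mono}) and (\ref{hold}) give $\partial_rE\ge-Cr^{1-a}-Cr(P^*)^{2/(p+1)}$. Since $E(R)\le C$, we obtain $E\le C+C(P^*)^{2/(p+1)}$ on $(0,R]$.

Given $r\le R/2$, use (\ref{hold}) to choose $r'\in(r/2,r)$ with $Q(r')\le C(P^*)^{2/(p+1)}$. Integrate (\ref{EP}) over $(r',2r)$ against the logarithmic measure. This gives $P(r)\le C+C(P^*)^{2/(p+1)}$. The same bound is clear for $r\ge R/2$, so $P^*\le C$.
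\end{proof}

\subsection{Interior blow up}

\begin{pro}\label{interior}
Let $u_n>0$ be classical solutions of $\Delta u_n+\lambda_nu_n+u_n^p=0$ in an open set $O$. Assume that $\lambda_n$ is bounded and that $P(u_n;x,r)\le C$ for all balls in $O$. Along a subsequence, $u_n$ is locally bounded outside a locally finite set $S\subset O$. For each $x\in S$ there are critical points $\xi_n\to x$ of $u_n$ such that $\delta_n:=u_n(\xi_n)^{-1/m}\to0$ and
\begin{equation}\label{ratio}
\lim_{\rho\to0}\ \limsup_{n\to\infty}\ \sup_{|y|\le\rho}\left|\frac{u_n(\xi_n+y)}{w_{\delta_n}(y)}-1\right|=0 .
\end{equation}
\end{pro}

\begin{proof}
By (\ref{mono}) and (\ref{hold}), $E(u_n;x,r)+Cr^2$ is nondecreasing in $r$, and it tends to $0$ with $r$. Averaging over $(r,2r)$ and using Caccioppoli's inequality, we get, for small balls,
\begin{equation}\label{EleP}
E(u_n;x,r)\le C\left(P+P^{\frac2{p+1}}+r^2\right),\qquad P=P(u_n;x,4r).
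\end{equation}
By a diagonal argument we may assume that, on each ball of a countable basis, $\sup u_n$ either is bounded or tends to infinity. Let $S$ be the set of points near which $u_n$ is not bounded. It is closed in $O$, and passing to further subsequences does not change it.

{\bf Step 1.} We show that almost every sphere with a given center avoids $S$.

Let $x\in S$. The doubling lemma \cite{PQS} gives $\xi_n\to x$ and $R_n\to\infty$ such that
\begin{equation}\label{doubling}
\delta_n:=u_n(\xi_n)^{-1/m}\to0,\qquad u_n\le2^m\delta_n^{-m}\quad\mbox{on }B(\xi_n,R_n\delta_n).
\end{equation}
The limits of $\delta_n^mu_n(\xi_n+\delta_n\cdot)$ belong to the family of solutions of $\Delta U+U^p=0$ in $\R^N$ with $U(0)=1$ and $0<U\le2^m$. This family is compact in $C^2_{loc}$, and $E(U;0,1)>0$ on it by (\ref{mono}). So $E(U;0,1)\ge c>0$. Monotonicity and (\ref{EleP}) now give
\begin{equation}\label{lower}
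\liminf_nP(u_n;x,r)\ge c>0\qquad\mbox{for all small }r,
\end{equation}
uniformly for $x$ in a compact subset of $S$. Such a subset is therefore covered by $Cr^{-a}$ balls of radius $2r$. Since $a<1$, the set $S$ has zero length, and the claim follows.

{\bf Step 2.} Let $\xi_n$ stay in a compact subset of $O$ and let $r_n\to0$. Assume that $E(u_n;\xi_n,Rr_n)\to\Theta>0$ for every $R>0$. We claim that
\[
\tilde u_n:=r_n^mu_n(\xi_n+r_n\cdot)\longrightarrow w_0\qquad\mbox{in }C^2_{loc}(\R^N\setminus\{0\}),
\]
and that $\Theta$ equals a number $\Theta_0$ which depends only on $N$ and $p$.

Along a subsequence, $\tilde u_n$ converges weakly in $H^1_{loc}$ to some $\tilde u$. It converges in $C^2_{loc}$ outside a blow up set $\tilde S$, to which Step 1 applies. By (\ref{mono}), $y\cdot\nabla\tilde u+m\tilde u=0$, so $\tilde u=|y|^{-m}\phi(y/|y|)$. Some sphere about $0$ avoids $\tilde S$. Hence $\phi$ is a $C^2$ solution of the equation in Proposition \ref{rigid} (i), and $\phi$ is $0$ or $c_p$.

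On any ball, the multipliers used for (\ref{EP}) and (\ref{mono}) express
\[
\int\left(|\nabla\tilde u_n|^2-\tilde u_n^{p+1}\right)\qquad\mbox{and}\qquad\int\left(\frac{N-2}2|\nabla\tilde u_n|^2-\frac N{p+1}\tilde u_n^{p+1}\right)
\]
as boundary integrals, up to $O(r_n^2)$. Since $p\ne p_N$, the same is true of $\int|\nabla\tilde u_n|^2$ and of $\int\tilde u_n^{p+1}$.

Let $y\ne0$, and take a small $r$ such that $\partial B(y,r)$ avoids $\tilde S$. Then $P(\tilde u_n;y,r)\to P(\tilde u;y,r)=O(r^{N-a})$, so $y\notin\tilde S$ by (\ref{lower}). In the same way $\Theta=\lim E(\tilde u_n;0,1)$ is determined by $\phi$, and it vanishes if $\phi=0$. This proves the claim.

{\bf Step 3.} Let $x\in S$, and take $\xi_n$, $\delta_n$ and a limit $U$ as in Step 1. The functions $E_n(r):=E(u_n;\xi_n,r)+Cr^2$ are nondecreasing and bounded for small $r$. We may assume that they converge pointwise. Set
\[
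\Theta_-:=\lim_{R\to\infty}\lim_nE_n(R\delta_n),\qquad\Theta_+:=\lim_{r\to0}\lim_nE_n(r),
\]
so that $0<\Theta_-\le\Theta_+<\infty$.

Step 2 applies with $\Theta=\Theta_-$ if $r_n/\delta_n\to\infty$ slowly enough. It applies with $\Theta=\Theta_+$ if $r_n\to0$ slowly enough. Hence $\Theta_-=\Theta_+=\Theta_0$. By monotonicity, Step 2 then applies whenever $\delta_n\ll r_n\ll1$. Consequently, for each $\e>0$ there are $R$ and $\rho$ such that, for large $n$,
\begin{equation}\label{neck}
|u_n(\xi_n+y)/w_0(y)-1|\le\e\qquad\mbox{for }R\delta_n\le|y|\le\rho .
\end{equation}

In particular $x$ is isolated in $S$, and $U=O(|y|^{-m})$. By Proposition \ref{rigid} (ii), $U=w_d(\cdot-y_0)$ for some $d>0$ and $y_0$. Its maximum is nondegenerate, so $u_n$ has a critical point $\xi_n+\delta_n(y_0+o(1))$. We take this point as the new $\xi_n$ and redefine $\delta_n$. The rescaled functions now converge locally to $w$. Since $w/w_0\to1$ at infinity, (\ref{ratio}) follows from (\ref{neck}).
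\end{proof}

\subsection{Proof of Theorem \ref{blow}}

{\bf Step 1.} There is no blow up at the boundary. Otherwise the doubling lemma, applied to the extension of $u_n$ by $0$, gives (\ref{doubling}) with $d_n:=\mathrm{dist}(\xi_n,\partial\Omega)\to0$. Gradient estimates give $d_n\ge c\delta_n$.

Let $\tilde u_n:=d_n^mu_n(\xi_n+d_n\cdot)$. Along a subsequence, $\tilde u_n\ge c$ on a fixed small ball about $0$. This follows from gradient estimates if $d_n/\delta_n$ is bounded, and from Lemma \ref{morrey} and Proposition \ref{interior} otherwise.

The rescaled domains converge locally in $C^2$ to a half space, and $-\Delta\tilde u_n+\tilde u_n\ge0$. By comparison and Hopf's lemma, $|\nabla\tilde u_n|\ge c$ on the part of their boundary which lies in $B(0,2)$. Scaling back,
\[
\int_{\partial\Omega}|\nabla u_n|^2\ge c\,d_n^{N-3-2m}=c\,d_n^{a-1}\longrightarrow\infty .
\]
This contradicts Lemma \ref{morrey}.

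{\bf Step 2.} By Step 1 and Proposition \ref{interior}, blow up occurs at finitely many points of $\Omega$. Near one of them write
\[
\rho^mu_n(\xi_n+\rho\,\cdot)=w_{\delta_n/\rho}(1+\psi_n).
\]
The function $\psi_n$ is smooth and vanishes at $0$ with its gradient, so it belongs to $X_{3/2}$. By (\ref{ratio}) and elliptic estimates, $\sup|\psi_n|$ and the norm of $\Pi\psi_n(0,\cdot)$ in $Z$ are as small as we wish when $\rho$ is small and $n$ is large.

Hence $\psi_n$ is the function of Proposition \ref{inner} (i), with $\mu=\lambda_n\rho^2$. This gives (\ref{tower}). A subsequence converges in $C^2$ away from the blow up points, and in $L^{p+1}$ because $w_\delta\le Cw_0$. The limit is positive by the strong maximum principle, so it is a singular solution.

{\bf Step 3.} We count the negative eigenvalues of $-\Delta-\lambda_n-pu_n^{p-1}$ by Dirichlet--Neumann bracketing. Fix $R$ large and $\rho$ small. The balls $B(\xi_{i,n},R\delta_{i,n})$ and the complement of the balls $B(\xi_{i,n},\rho)$ contribute $O(1)$. On an annulus $R\delta<r<\rho$, (\ref{tower}) and (\ref{V}) give
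\[
r^2(\lambda_n+pu_n^{p-1})=\frac{(N-2)^2}4+\omega^2+O\left((\delta/r)^{a/2}+r^{3/2}\right).
\]
So the potential lies between two radial potentials of this form. In the variable $t=\log r$ they lead to the operators $-\partial_t^2-\Delta_{S^{N-1}}-\omega^2\pm\epsilon(t)$, where $\epsilon$ is small and has bounded integral.

Since $\omega^2<N-1$, nonradial modes have no negative Dirichlet eigenvalue. By the Pr\"ufer transformation, the radial mode has $\frac\omega\pi\log\frac1\delta+O(1)$ of them. With Neumann conditions, each mode gains at most two negative eigenvalues, and modes above a fixed degree have none. \qed

\section{Bubble towers in general domains}

\subsection{The Cauchy data mapping}

Let $(\lambda_*,u_*)$ be a singular solution in $\Omega_*=h_*(\Omega_0)$, with singular points $x_1,\dots,x_k$. Take $\rho$ so small that the balls $\overline B(x_i,3\rho)$ are disjoint and contained in $\Omega_*$, and that
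\[
\rho^mu_*(x_i+\rho\,\cdot)=U(-\infty,\lambda_*\rho^2,\varphi_i^*)
\]
for some $\varphi_i^*$. This is possible by elliptic estimates and Proposition \ref{inner} (i). Let $D:=\Omega_*\setminus\bigcup_i\overline B(x_i,\rho)$.

Choose cutoff functions $\chi_i$ supported in $B(x_i,3\rho)$ and equal to $1$ on $B(x_i,2\rho)$. Choose $\chi_0$ equal to $1$ near $\partial\Omega_*$ and to $0$ on all these balls. For $h$ near $h_*$ and $\xi=(\xi_i)$ near $(x_i)$,
\[
T(x):=x+\chi_0(x)\left(h\circ h_*^{-1}(x)-x\right)+\sum_i\chi_i(x)(\xi_i-x_i)
\]
is a diffeomorphism from $\Omega_*$ onto $h(\Omega_0)$. We write $\Delta_Tv:=(\Delta(v\circ T^{-1}))\circ T$. We denote by $\K^iv$ the Cauchy data on $S^{N-1}$ of $\rho^mv(x_i+\rho\,\cdot)$.

The unknown is $z=(\lambda,\xi,\varphi,v)$, where $\varphi\in Z^k$ and $v\in W^{2,q}(D)$ vanishes on $\partial\Omega_*$. For $s\in[-\infty,0]^k$ we define
\[
F(s,z,h):=\Big(\Delta_Tv+\lambda v+|v|^p,\ \big(\K^iv-\K(s_i,\lambda\rho^2,\varphi_i)\big)_i\Big)\in L^q(D)\times\mathcal T^k .
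\]
This map is $C^1$ in $(z,h)$. We restrict it to a small open neighborhood $\mathcal O$ of $(z_*,h_*)$, where $z_*$ corresponds to $(\lambda_*,u_*)$, and we call it a {\it chart}.

At a zero of $F$, the function $v\circ T^{-1}$ and the rescaled functions $U(s_i,\lambda\rho^2,\varphi_i)$ in $B(\xi_i,\rho)$ have matching Cauchy data. By Hopf's lemma for $u_*$, we have $v>0$ if $\mathcal O$ is small. So these functions form a solution in $h(\Omega_0)$ if all $s_i$ are finite, and a singular solution otherwise. We say that the zero {\it represents} this solution.

\begin{lem}\label{capture}
Let $(-\infty,z,h)$ represent $(\lambda,u)$. Let $(\lambda_n,u_n)$ be solutions or singular solutions in $h_n(\Omega_0)$, with $h_n\to h$, $\lambda_n\to\lambda$ and $u_n\to u$ in $L^1(\R^N)$. Assume (\ref{tower}), with $\xi_{i,n}\to\xi_i$ and $0\le\delta_{i,n}\to0$. Then, for large $n$, $(\lambda_n,u_n)$ is represented by a zero $(s_n,z_n,h_n)$ with $s_{i,n}=\log(\delta_{i,n}/\rho)$, and $z_n\to z$.
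\end{lem}

\begin{proof}
By elliptic estimates, $u_n\circ T_n\to u\circ T$ in $C^2$ away from the points $x_i$. With (\ref{tower}), this shows that $u_n(\xi_{i,n}+\cdot)/w_{\delta_{i,n}}-1$ converges uniformly on $B(0,\rho)$ to $u(\xi_i+\cdot)/w_0-1$. Its supremum norm is therefore less than $\e_0$ for large $n$. After rescaling it belongs to $X_{3/2}$, and its trace converges. The uniqueness in Proposition \ref{inner} (i) concludes the proof.
\end{proof}

\begin{lem}\label{fred}
If $\mathcal O$ is small enough, then at every point $(-\infty,z,h)$ of the chart, $D_zF$ is Fredholm of index $1-k$ and $D_{(\varphi,v,h)}F$ is onto.
\end{lem}

\begin{proof}
Both properties are open, so we work at $(z_*,h_*)$. Let $L:=\Delta+\lambda_*+pu_*^{p-1}$.

{\bf Step 1.} Let $\hat\varphi$ denote the harmonic extension of $\varphi$ to the unit ball. The function $D_\varphi U\cdot\varphi-c_p\hat\varphi$ has boundary values of degree at most $1$, and its Laplacian is controlled in $W^{1,q}$ near the sphere. It is thus controlled in $W^{3,q}$ there, and its Cauchy data depend compactly on $\varphi$. So $D_{(\varphi,v)}F$ is a compact perturbation of
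\[
(\varphi,v)\longmapsto\Big(\Delta v,\ \big(\K^iv-c_p(\hat\varphi_i,\partial_r\hat\varphi_i)|_{S^{N-1}}\big)_i\Big).
\]

If the $\varphi_i$ range over all of $W^{2-1/q,q}(S^{N-1})$, this operator is an isomorphism. Indeed, after subtracting from $v$ a function with the prescribed Cauchy data, we are left with the Dirichlet problem for $\Delta$ in $\Omega_*$. Since $Z$ has codimension $N+1$, the index of $D_{(\varphi,v)}F$ is $-(N+1)k$. The variables $\lambda$ and $\xi$ add $1+Nk$.

{\bf Step 2.} The range of $D_{(\varphi,v,h)}F$ is closed by Step 1. Let $(G,\ell)\in L^{q'}(D)\times(\mathcal T^k)^*$ annihilate it. Then
\begin{equation}\label{ann}
\int_DG\,L\phi+\ell\big((\K^i\phi)_i\big)=0
\end{equation}
for every $\phi\in W^{2,q}(D)$ which vanishes on $\partial\Omega_*$.

A variation of $h$ changes $T$ by a vector field $X$, which is arbitrary on $\partial\Omega_*$ and vanishes near the balls. It changes $F$ by $(-L(X\cdot\nabla u_*),0)$. Here $X\cdot\nabla u_*\in W^{2,q}(D)$, because $\partial\Omega_*$ is $C^3$. So (\ref{ann}) also holds for $\phi=X\cdot\nabla u_*$. Since $\nabla u_*\ne0$ on $\partial\Omega_*$, the traces of these functions are dense in $W^{2-1/q,q}(\partial\Omega_*)$. Hence (\ref{ann}) holds for all $\phi\in W^{2,q}(D)$.

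It follows that $G$, extended by $0$ outside $\Omega_*$, solves $LG=0$ in the connected open set $\R^N\setminus\bigcup_i\overline B(x_i,\rho)$, where the potential is bounded. By elliptic regularity and unique continuation, $G=0$. Then $\ell=0$ by (\ref{ann}).
\end{proof}

\subsection{Generic domains}

Countably many charts suffice to represent, with $s=-\infty$, all singular solutions in all domains $h(\Omega_0)$. To see this, fix $k$ and rational values of $C$ and $r_0$. Consider the quadruples $(h,\lambda,u,\xi)$, where $(\lambda,u)$ is a singular solution in $h(\Omega_0)$ with singular points $\xi_1,\dots,\xi_k$, satisfying (\ref{tower}) with all $\delta_i=0$. They form a subset of the separable metric space $C^l\times\R\times L^1\times\R^{Nk}$. By Lemma \ref{capture}, each of them has a neighborhood in this subset which is represented in one chart. We conclude by Lindel\"of's property.

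By Lemma \ref{fred}, the zeros of $F(-\infty,\cdot,\cdot)$ in a chart form a separable $C^1$ Banach manifold. The projection $(z,h)\mapsto h$ on it is Fredholm of index $1-k\le0$. By the Sard--Smale theorem \cite{S}, a generic $h$ is a regular value of all these projections. For such $h$, the operator $D_zF$ is onto at every zero $(-\infty,z,h)$. Hence $k=1$ and $D_zF$ is invertible.

If $\lambda$ is prescribed, the same argument applies with index $-k<0$, and a generic $h$ has no zero at all. This was used in Application 2.

\subsection{Proof of Theorem \ref{gen}}

Fix a generic $h$ as above and drop it from the notation. Let $(\lambda_*,u_*)$ now be any singular solution in $\Omega=h(\Omega_0)$. It has one singular point $\xi_*$. It is represented in some chart by a zero $(-\infty,z_0)$ at which $D_zF$ is invertible.

{\bf Step 1.} By Proposition \ref{inner} (ii) and the implicit function theorem, $F(s,\cdot)$ has a unique zero $z(s)$ near $z_0$ for all sufficiently negative $s$. It is $C^1$ in $s$ and tends to $z_0$. Define the complex vector $\dot z=(\dot\lambda,\dot\xi,\dot\varphi,\dot v)$ by
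\begin{equation}\label{zdot}
D_zF(-\infty,z_0)\,\dot z=(0,\K_1).
\end{equation}
We differentiate $F(s,z(s))=0$ and then integrate from $-\infty$. This gives
\[
z'(s)=-\Re(\zeta e^{-\zeta s}\dot z)+o(e^{as/2}),\qquad z(s)=z_0+\Re(e^{-\zeta s}\dot z)+o(e^{as/2}).
\]
With $\delta=\rho e^s$ we obtain a curve of solutions satisfying (\ref{osc}), where $\Lambda=\rho^\zeta\dot\lambda$.

We have $u_\delta(\xi+\cdot)\le2w_\delta$ on $B(0,\rho)$, and $u_\delta$ is bounded elsewhere. This gives the convergence in $L^{p+1}$. The functions $\delta^mu_\delta(\xi+\delta\,\cdot)$ converge to $w$ in $C^2_{loc}$, and they have a critical point at $0$ with value $1$. Hence $\max u_\delta=\delta^{-m}$ for small $\delta$.

{\bf Step 2.} We prove that $\dot\lambda\ne0$. Assume that $\dot\lambda=0$, and let $L:=\Delta+\lambda_*+pu_*^{p-1}$. Define $\Phi_0$ in $B(\xi_*,\rho)$ by
\[
\rho^m\Phi_0(\xi_*+\rho\,\cdot)=U_1+D_\varphi U\cdot\dot\varphi .
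\]
Then $L\Phi_0=0$ away from $\xi_*$. Equation (\ref{zdot}) says that
\[
\Phi:=\left\{\begin{array}{ll}
\Phi_0-\dot\xi\cdot\nabla u_*&\mbox{in }B(\xi_*,\rho),\\[1mm]
\dot v\circ T^{-1}-(\chi_1\circ T^{-1})\,\dot\xi\cdot\nabla u_*&\mbox{in }T(D)
\end{array}\right.
\]
solves $L\Phi=0$ in $\Omega\setminus\{\xi_*\}$ and vanishes on $\partial\Omega$.

For two solutions of $L\phi=0$ in the punctured ball, the number
\[
[\phi_1,\phi_2]:=\int_{\partial B(\xi_*,r)}(\phi_1\partial_r\phi_2-\phi_2\partial_r\phi_1)
\]
does not depend on $r$. Since $L$ is real, Green's formula in $\Omega\setminus B(\xi_*,r)$ gives $[\overline\Phi,\Phi]=0$.

We now compute this number at the singular point. By Proposition \ref{inner} and Schauder estimates,
\[
\Phi_0=w_0\left(\alpha'r^\zeta+O(r)\right),\qquad\partial_ju_*=w_0\left(-m\theta_j/r+O(r^{1/2})\right),
\]
where $\alpha'=\alpha\rho^{-\zeta}\ne0$. Both expansions can be differentiated once. Their leading terms are orthogonal on spheres, so $[\partial_ju_*,\Phi_0]=O(r^a)$, and this number must be $0$.

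Next, by (\ref{expU}), $u_*$ is the $C^2$ limit near $\partial B(\xi_*,r)$ of solutions which are smooth in the whole ball. Green's formula for the derivatives of these solutions gives $[\partial_iu_*,\partial_ju_*]=0$. Letting $r\to0$, we are left with
\[
[\overline\Phi,\Phi]=[\overline\Phi_0,\Phi_0]=2i\omega\,c_p^2\,|\alpha'|^2\,|S^{N-1}|\ne0 .
\]
This contradiction proves (ii).

{\bf Step 3.} By Theorem \ref{blow}, Lemma \ref{capture} and the uniqueness of $z(s)$, any sequence of solutions converging to $(\lambda_*,u_*)$ in $\R\times L^{p+1}$ eventually lies on its curve. So all solutions in some neighborhood of $(\lambda_*,u_*)$ lie on this curve. Together with Theorem \ref{blow}, this gives (iii).

Finally, let $(\lambda_n,u_n)$ be singular solutions with $|\lambda_n|+\En(u_n)\le K$. On the curve of each, choose a solution at distance less than $1/n$ from it, with maximum larger than $n$. By Theorem \ref{blow}, a subsequence converges to a singular solution $(\lambda_*,u_*)$, and so does $(\lambda_n,u_n)$. For large $n$, the end of the curve of $(\lambda_n,u_n)$ then lies on the curve of $(\lambda_*,u_*)$. Both curves are parametrized by the maximum, so $(\lambda_n,u_n)=(\lambda_*,u_*)$. This completes the proof of (i). \qed

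\subsection{Proof of Theorems \ref{var} and \ref{main}}

\begin{proof}[Proof of Theorem \ref{var}]
Let $d$ be the distance to $\partial\Omega$. The map $u\mapsto u/d$ is bounded from $W^{2,q}\cap W^{1,q}_0$ to $L^\infty$, and $\inf u/d>0$ for every solution. So $u\mapsto u^p=d^p(u/d)^p$ is real analytic near every solution. By the Lyapunov--Schmidt reduction, the set of solutions is locally the analytic image of a finite dimensional real analytic set, under a homeomorphism.

Such sets are locally connected by rectifiable arcs \cite{L}. Hence any two points of the given connected set are joined by a rectifiable path of solutions with $\lambda\in I$. We may take this path injective and Lipschitz.

Solutions are critical points of $J(\lambda,u):=\int_\Omega e(u)$, and $J=\kappa\En$ on them. Along the path, therefore,
\[
\kappa\,d\En=-\frac12\left(\int_\Omega u^2\right)d\lambda,\qquad\mbox{so that}\qquad\left|d\,\En^{\frac{p-1}{p+1}}\right|\le C\,|d\lambda|
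\]
by H\"older's inequality.

Join a fixed solution to one of energy larger than $K$, and stop the path when the energy first reaches $K$. For large $K$, the total variation of $\lambda$ along it is at least $cK^{(p-1)/(p+1)}$. By Banach's indicatrix formula, this variation is the integral over $\lambda$ of the number of points of the path with parameter $\lambda$. That number is at most $\#(\lambda,K)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \cite{CR,R}, there is a connected set $\Gamma$ of solutions which is unbounded in $\R\times C(\overline\Omega)$ and has $(\lambda_1,0)$ in its closure. There are three cases.

If $\lambda$ is not bounded below on $\Gamma$, then (a) holds.

If $\lambda$ is bounded on $\Gamma$ and the energy is not, Theorem \ref{var} shows that the number of solutions is unbounded on a compact interval. This gives (b).

If both are bounded, then $\max u$ is unbounded on $\Gamma$, and Theorem \ref{blow} gives a singular solution $(\lambda_*,u_*)$. By (\ref{osc}), $\lambda(\delta)-\lambda_*$ changes sign infinitely many times as $\delta\to0$. So (\ref{P}) has infinitely many solutions for $\lambda=\lambda_*$, and (b) holds.

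In a strictly star-shaped domain, (\ref{poho}) shows that only the last case occurs, and that $0<\lambda_*<\lambda_1$.
\end{proof}

\end{document}
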